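\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Op}{Op}
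\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}
\title{A Geometric BPHZ Theorem for Singular SPDEs on Manifolds and Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We renormalise subcritical equations of the form
\[
\partial_t u+\cL u=\sum_{l=0}^m G_l(u,\nabla u,\ldots,\nabla^n u)\,\xi_l
\]
on an arbitrary vector bundle over a closed Riemannian manifold. The operator $\cL$ is uniformly elliptic, of any even order, and the $\xi_l$ are white noises or smoother Gaussian noises. No condition on the nonlinearity is needed beyond subcriticality. The counterterms are universal polynomials in the curvatures, the coefficients of $\cL$ and their covariant derivatives, with coefficients depending on the principal symbol. The limit does not depend on the regularisation.

When $\cL$ is a Laplacian, finitely many constants suffice, they are the same on all manifolds, and curvature enters only through trees of degree at most $-2$. This confirms predictions of Hairer and Singh, who treated three particular equations.
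\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is concerned with the renormalisation of singular stochastic PDEs on vector bundles. Let $M$ be a closed Riemannian manifold and let $E,F^1,\ldots,F^m$ be vector bundles over $M$, each with a metric and a compatible connection. We consider equations of the form
\begin{equation}\label{eq:spde}
\partial_t u+\cL u=\sum_{l=0}^m G_l(\bu)\,\xi_l\;,\qquad \bu=(u,\nabla u,\ldots,\nabla^n u)\;.
\end{equation}
Here $u$ is a section of $E$, $\cL$ is uniformly elliptic of order $\beta>n$, $\xi_0=1$, the other $\xi_l$ are $F^l$-valued noises, and the $G_l$ are smooth fibre preserving maps with values in $L(F^l,E)$. Solving such an equation involves three tasks.
\begin{enumerate}
\item Showing that the solution depends continuously on finitely many polynomial functionals of the noise.
\item Describing how counterterms in the equation act on these functionals.
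\item Finding counterterms for which the functionals converge when the regularisation is removed.
\end{enumerate}
On the flat torus all three are settled \cite{Hai14,BHZ19,BCCH21}, the last one by the BPHZ theorems of \cite{CH16,HSt24}. On manifolds, Hairer and Singh \cite{HS23} address the first two in general and carry out the third by hand for the g-PAM, $\Phi^4_3$ and $\phi^3_4$ equations. In \cite[Section~15]{HS23} they predict that, for a covariant regularisation, the counterterms are always finite combinations of local geometric expressions. They also predict that for a Laplacian no curvature appears as long as all trees have degree greater than $-2$.

Our main result, Theorem~\ref{thm:main}, proves this for every subcritical equation \eqref{eq:spde} driven by white noises, or by Gaussian noises of any better regularity whose covariance is a function of $\partial_t$ and $\Delta$. It gives convergence of the renormalised solutions, and the counterterms are given by the same formula on all manifolds and bundles. The following special cases are worked out in Section~\ref{sec:examples}.
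\begin{itemize}
\item The $E$-valued $\Phi^4$ equation is renormalised, in its full subcritical regime, by a single constant which does not depend on the geometry.
\item Equations of generalised KPZ or PAM type are renormalised, in their full subcritical regime, by the constants of the flat torus.
\item The $\phi^3$ equation with space-time white noise can be solved in dimension $5$, the last subcritical one. It requires three constants, one of which multiplies the scalar curvature.
\end{itemize}

The closest earlier result is due to Broux, Singh and Steele \cite{BSS25}. They prove convergence of renormalised models for variable coefficient equations on $\RR^d$, with translation invariant noises and mollifiers. For second order operators they show that the counterterms can be chosen to depend on a finite jet of the coefficients in the given coordinates. They single out a geometric BPHZ theorem as the ingredient still missing on manifolds. Particular equations on manifolds were solved in \cite{BB16,DDD19,BDFT23}, and Anderson operators without translation invariance are treated in \cite{FMM26}.

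Our proof uses the flow equation of Polchinski \cite{Pol84}, in the form introduced for SPDEs by Duch \cite{Duc21} after work of Kupiainen \cite{Kup16}. The truncated flow with a remainder is taken from \cite{DGR23}, and coordinates built from elementary differentials from \cite{CF24a,CF24b}. Initial data are treated by subtracting a stationary term, as in \cite{DD03,BCCH21}. Flow equations were used for perturbative $\varphi^4_4$ theory on manifolds by Kopper and M\"uller \cite{KM07}. The idea of obtaining covariant counterterms from a scaling expansion in the curvature is due to Hollands and Wald \cite{HW02}. What we add is a class of distributions with such expansions which is stable under the flow, uniformly in the regularisation, and a solution theory for \eqref{eq:spde} built on it.

\begin{remark}
We prove convergence of solutions directly and do not construct models in the sense of \cite{HS23}. We do not cover systems which are subcritical only when their components are given different regularities, nor non-trivial scalings on $M$. We also exclude non-Gaussian noises, noises that are white in time but coloured in space, and equations mixing spatial with space-time noises.
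\end{remark}

\subsection*{Outline of the stochastic part}
Section~\ref{sec:setting} contains the setting and the main result. In Section~\ref{sec:natural} we introduce natural families of distributions, which have a universal expansion in the curvature at every scale. We show that they are stable under adding an edge and under integration over scales. In Section~\ref{sec:graphs} this gives a BPHZ theorem for Feynman graphs on $M$, a geometric counterpart of \cite{Hai18}, from which the stochastic estimates follow in Section~\ref{sec:stochastic}. The heat kernel expansions needed as input are deferred to Section~\ref{sec:kernels}.

\subsection*{Outline of the analytic part and applications}
Section~\ref{sec:solutions} shows that the solution is a locally Lipschitz function of the stochastic objects and completes the proof of the main theorem. Section~\ref{sec:examples} identifies the counterterms for the examples above.

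\section{Geometric Setting and Main Result}\label{sec:setting}

We write $d=\dim M$, $X=\RR\times M$, $z=(t,x)$, and $\Delta=\nabla^*\nabla$ on any bundle. We write $\cL=\sum_{i\le\beta}A_i\nabla^i$ with $A_i$ a section of $S^iTM\otimes\operatorname{End}E$. Uniform ellipticity means that $\beta$ is even and that the real part of $(-1)^{\beta/2}A_\beta(\zeta,\ldots,\zeta)$ is positive definite for $\zeta\neq0$.

Time has scaling $\beta$, so that $|z-z'|=|t-t'|^{1/\beta}+d(x,x')$. By $\partial^k$ we denote any composition of time derivatives and covariant derivatives of scaled order $|k|$. The H\"older--Besov spaces on $M$ are denoted by $\cC^a$, and $0\in\NN$. We freely use the standard boundedness and smoothing properties of $e^{-t\cL}$ on Sobolev and H\"older--Besov spaces, and the classical local theory of semilinear parabolic equations, c.f.\ \cite{Lun95}.

\subsection{Local expressions}
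Let $P\to M$ be the principal bundle whose elements consist of an orthonormal frame of each of $TM$, $E$ and the $F^l$. For $p\in P$, let $J(p)$ be the list of components, in the frame $p$, of the tensors $\nabla^jR$ and $\nabla^jA_i$, where $R$ is the curvature of any of these bundles. We give them the \emph{weights} $j+2$ and $j+\beta-i$ respectively. Only $A_\beta$ has weight $0$.

\begin{definition}
A \emph{local expression of weight $j$} is an equivariant function of $J$ which is a homogeneous polynomial of weight $j$ in the variables of positive weight, with coefficients that are smooth functions of $A_\beta$. An object is \emph{universal} if it depends on $M$, the bundles and $\cL$ only through $d$, $\beta$ and the ranks.
\end{definition}

For $p$ above $x$ we use the coordinates $v\mapsto\exp_x(pv)$ and trivialise all bundles by parallel transport along rays. We need the following classical fact \cite[Appendix~II]{ABP73}.
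\begin{itemize}
\item[(N)] In these coordinates, the Taylor coefficients at $0$ of order $j$ of the metric, and those of order $j-1$ of the connection forms, are universal polynomials of weight $j$ in $J(p)$.
\end{itemize}

\subsection{Noises and nonlinearities}

\begin{assumption}\label{ass:noise}
The noises $\xi_1,\ldots,\xi_m$ are independent, centred and Gaussian. Either they are all \emph{dynamic}, with covariance operators $m_l(-i\partial_t,\Delta)$, and we set $\fd=d+\beta$. Or they are all \emph{static}, that is constant in time, with covariance operators $m_l(0,\Delta)$, and we set $\fd=d$. The functions $m_l\geq0$ are smooth on $\RR^2$, even in the first variable, and satisfy
\begin{equation}\label{eq:symbol}
|\partial_\omega^a\partial_\lambda^bm_l(\omega,\lambda)|\lesssim_{a,b}(1+|\omega|^{1/\beta}+|\lambda|^{1/2})^{-2s_l-\beta a-2b}
\end{equation}
for some $s_l\in[0,\fd/2]$.
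\end{assumption}

We set $|\xi_l|=s_l-\fd/2$ and $|\xi_0|=0$. White noise is the case $m_l=1$, and $m_l=(1+\omega^2+\lambda^\beta)^{-s_l/\beta}$ gives a noise of any better regularity. We regularise by
\[
\xi_l^\eps=\varrho(-i\eps^\beta\partial_t,\eps^2\Delta)\,\xi_l\;,\qquad\xi_0^\eps=1\;,
\]
where $\varrho$ is a Schwartz function with $\varrho(0)=1$ and $\varrho(-\omega,\lambda)=\overline{\varrho(\omega,\lambda)}$. This includes the heat kernel regularisation of \cite{HS23}.

Fix $\alpha\in\RR\setminus\NN$, to be thought of as a regularity of $u$. Suppose that $H(\bu)$ is polynomial in the variables $\nabla^ku$ with $k>\alpha$, with coefficients smooth in $x$ and the other variables. We let $\deg H\le0$ be the minimum of $\sum_i(\alpha-k_i)$ over the monomials $\prod_i\nabla^{k_i}u$ present in $H$.

\begin{assumption}[Subcriticality]\label{ass:sub}
Each $G_l$ is of this form and, unless it vanishes,
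\[
\bar\delta_l:=|\xi_l|+\deg G_l+\beta-\alpha>0\;.
\]
\end{assumption}

We discard the indices $l$ with $G_l=0$. We assume that some $G_l$ depends on $\bu$ and write $\delta$ for the smallest $\bar\delta_l$ among these.

\subsection{Trees and counterterms}
A \emph{tree} $\tau$ is a plane rooted tree with vertex set $V_\tau$, vertex labels $l(v)\in\{0,\ldots,m\}$ and edge labels $k(e)\in\{0,\ldots,n\}$. If the edges from $v$ to its children have labels $k_1,\ldots,k_{q_v}$, we let $\Upsilon_v$ be the derivative of $G_{l(v)}$ with respect to $\nabla^{k_1}u,\ldots,\nabla^{k_{q_v}}u$. We only consider trees for which no $\Upsilon_v$ vanishes identically. This property passes to subtrees. We set
\[
\tau!=\prod_vq_v!\;,\qquad|\tau|=\sum_e(\beta-k(e))+\sum_v|\xi_{l(v)}|\;.
\]
A \emph{pairing} $\pi$ is a set of disjoint pairs of vertices with equal non-zero labels. For $\gamma=(\tau,\pi)$ we define $|\gamma|$ like $|\tau|$, but with the second sum restricted to paired vertices, so that $|\gamma|\geq|\tau|$. Let $\fT_-$ be the set of all $\gamma$ with $\pi\neq\emptyset$ and $|\gamma|\le0$. The renormalised right-hand side is
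\begin{equation}\label{eq:force}
\cF^\eps[u]=\sum_lG_l(\bu)\xi_l^\eps+\sum_{\gamma=(\tau,\pi)\in\fT_-}\frac1{\tau!}\sum_{|k|\le-|\gamma|}\Big\langle c_\eps^{\gamma,k},\bigotimes_{v\in V_\tau}\partial^{k_v}\big(\Upsilon_v(\bu)\,\xi^{\eps,\pi}_v\big)\Big\rangle\;.
\end{equation}
Here $\xi_v^{\eps,\pi}$ is $1$ if $v$ is paired and $\xi^\eps_{l(v)}$ otherwise. The covariant derivatives in $\partial^{k_v}$ are symmetrised, $k_v=0$ at the root, and $|k|=\sum_v|k_v|$. The tensor field $c_\eps^{\gamma,k}$ is contracted with all indices except for the $E$-index of the root.

\begin{lemma}\label{lem:power}
Under Assumption~\ref{ass:sub} the following hold.
\begin{enumerate}
\item Every tree satisfies $|\tau|+\sum_v\deg\Upsilon_v\geq\alpha-\beta+\sum_v\bar\delta_{l(v)}$. In particular $\fT_-$ is finite.
\item Every tree with at least one edge satisfies $|\tau|>\min_l|\xi_l|$.
\item The function $\cF^\eps[u]$ involves only $u,\ldots,\nabla^{\beta-1}u$, and $\deg\cF^\eps>\alpha-\beta$.
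\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating with respect to $\nabla^ku$ raises the degree by at least $k-\alpha$. The left-hand side in (1) is therefore at least $\sum_v(\bar\delta_{l(v)}+\alpha-\beta)+(|V_\tau|-1)(\beta-\alpha)$.

For (2), let $\zeta=\min_l|\xi_l|$, so that $\zeta+\beta>\alpha$. Let the root have label $l$ and edges $k_1,\ldots,k_q$. By induction, $|\tau|\geq|\xi_l|+\sum_i(\zeta+\beta-k_i)$. The summands with $k_i<\alpha$ are positive, which settles the case where there are no others. If $q'\geq1$ of the $k_i$ exceed $\alpha$, then some monomial of $G_l$ contains the corresponding factors. Hence $|\tau|>\alpha-\beta+q'(\zeta+\beta-\alpha)\geq\zeta$.

For (3), give $\partial^ku$ the degree $(\alpha-|k|)\wedge0$, also when it contains time derivatives. Applying $\partial^k$ lowers degrees by at most $|k|$. By (1), every monomial in \eqref{eq:force} thus has degree greater than $\alpha-\beta$, and then so does each of its factors.
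\end{proof}

\subsection{Main result}
If $\alpha>0$ we set $\eta=\alpha$. If $\alpha<0$ we fix any $\eta\in[\alpha,0)$ with $\eta>-\delta$.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:noise} and~\ref{ass:sub} there exist smooth tensor fields $c^{\gamma,k}_\eps$ and smooth random sections $Y_\eps$ of $E$ over $X$ with the following properties.
\begin{enumerate}
\item Each $c^{\gamma,k}_\eps$ is a universal polynomial, of weight at most $-|\gamma|-|k|$, in the components of $J$ of positive weight. Its coefficients depend only on $A_\beta$, $\eps$, $\varrho$ and the $m_l$.
\item The sections $Y_\eps$ converge in probability as distributions. They vanish if $\alpha>0$.
\item Let $v_0^\eps$ be smooth, possibly random, sections converging in probability to $v_0$ in $\cC^\eta$. Let $u_\eps$ be the classical solution of
\begin{equation}\label{eq:renormalised}
\partial_tu_\eps+\cL u_\eps=\cF^\eps[u_\eps]\;,\qquad u_\eps(0)=Y_\eps(0)+v_0^\eps\;.
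\end{equation}
There is a random $T>0$ such that $u_\eps$ exists on $[0,T]$ with probability tending to $1$, and $u_\eps-Y_\eps$ converges in probability in $\cC([0,T],\cC^\eta)$. The limit of $u_\eps$ depends neither on $\varrho$ nor on the approximation of $v_0$.
\item If $\alpha+\delta>0$ and $\eta=\alpha$, then $Y_\eps(0)$ converges in probability in $\cC^\alpha$. In this case \textup{(3)} applies to any smooth initial data converging in $\cC^\alpha$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:laplace}
Let $\cL=\Delta+Q$ with $Q$ a section of $\operatorname{End}E$. Then $c^{\gamma,k}_\eps=\sum_iC_i(\eps)P_i$, where the $P_i$ are finitely many fixed equivariant polynomials in the curvatures, $Q$ and their covariant derivatives, and the $C_i(\eps)$ are universal constants. If $|\gamma|+|k|>-2$, then $c^{\gamma,k}_\eps$ is the constant tensor which the theorem assigns to trivial bundles over a flat torus.
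\end{corollary}

\begin{proof}
The symbol $A_2$ is parallel and has the same components in all frames, and $A_1=0$. All remaining components of $J$ have weight at least $2$. Averaging over the structure group makes the polynomials equivariant.
\end{proof}

\section{Natural Families of Distributions}\label{sec:natural}

Let $I$ be a finite ordered set with first element $o$, partitioned into \emph{blocks}. Let $Q_I$ be the quotient of $X^I$ by the group which translates the times in each block by a common amount. A distribution on $X^I$ which is invariant under this group is identified with one on $Q_I$, by integrating test functions along the orbits. Each $i\in I$ carries a tensor bundle, which we suppress from the notation.

As coordinates on $Q_I$ we use the positions $x_i$ and the times $t_i$ measured from the first element of the block of $i$. We set $|q|=\sum_i(d(x_i,x_o)+|t_i|^{1/\beta})$ and
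\[
[\Phi]_{\mu;r,\ell}(x)=\sup_{q\,:\,x_o=x}\;\max_{|k|\le r}\;(1+|q|/\mu)^{-\ell}\mu^{|k|}|\partial^k\Phi(q)|\;.
\]
This quantity is increasing in $\mu$. All families below are indexed by $\mu\in(0,1]$ and continuous in $\mu$. For distributions on $Q_I$ we write $T_\mu=\cO(\mu^a)$ if for every $\ell$ there is an $r$ such that
\[
|T_\mu(\Phi)|\lesssim\mu^a\int_M[\Phi]_{\mu;r,\ell}(x)\,dx\;.
\]

For $p$ above $x$, the configurations with $x_o=x$ near the diagonal have coordinates $w=(v_i,t_i)$, where $x_i=\exp_x(pv_i)$. We write $\mu\cdot w=(\mu v_i,\mu^\beta t_i)$. Let $\Phi_p(w)$ be $\Phi$ in these coordinates, multiplied by a fixed radial cutoff in each $v_i$ which equals $1$ near $0$ and is supported within the injectivity radius.

A family of distributions $S$ in the variable $w$ is \emph{bounded} if for every $\ell$ there is an $r$ with $|S(\varphi)|\lesssim\sup_w\max_{|k|\le r}(1+|w|)^{-\ell}|\partial^k\varphi(w)|$. For distribution valued local expressions we require this of all coefficients and their derivatives in $A_\beta$, locally uniformly in $A_\beta$. For such an expression we set
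\[
\Op_\mu(S)(\Phi)=\int_MS(J(p))\big(w\mapsto\Phi_p(\mu\cdot w)\big)\,dx\;.
\]
By equivariance the integrand does not depend on the choice of $p$ above $x$. If $S_\mu$ is bounded, then $\Op_\mu(S_\mu)=\cO(1)$.

\begin{definition}
A \emph{natural family of degree $a$} is a family $T_\mu$, together with bounded families $S^j_\mu$ of universal local expressions of weight $j\in\NN$, such that for every $N$
\[
T_\mu=\sum_{j<N}\mu^{a+j}\Op_\mu(S^j_\mu)+\cO(\mu^{a+N})\;.
\]
\end{definition}

A smooth kernel $\sK_\mu(z,z')$ is \emph{dynamic} if it depends on the times through $t-t'$, and \emph{static} if it does not depend on them. In the static case time is omitted from what follows. For kernels, $\cO(\mu^a)$ means that $\mu^{|k|}|\partial^k\sK_\mu|\lesssim\mu^a(1+|z-z'|/\mu)^{-\ell}$ for all $k$ and $\ell$.

\begin{definition}
A \emph{natural kernel of size $a$} is a family $\sK_\mu$, together with universal local expressions $\sK^j_\mu$ of weight $j$ that are bounded in Schwartz space, such that for every $N$
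\[
\sK_\mu(z,z')=\sum_{j<N}\mu^{a+j}\,\sK^j_\mu(J(p))\Big(\frac{t-t'}{\mu^\beta},\frac v\mu\Big)+\cO(\mu^{a+N})\;.
\]
Here $x=\exp_{x'}(pv)$, and the sum is multiplied by the cutoff in $v$.
\end{definition}

Our families will also depend on regularisation parameters, and all bounds are understood to be uniform in them. We say that a family \emph{converges} if, for each fixed $\mu$, it converges together with its coefficients and their derivatives in $A_\beta$. This is meant weakly for distributions and locally in $\cC^\infty$ for kernels.

\subsection{Adding an edge}

\begin{lemma}\label{lem:edge}
Let $T_\mu$ and $T'_\mu$ be natural families on $Q_I$ and $Q_{I'}$ of degrees $a$ and $a'$, and let $\sK_\mu$ be a natural kernel of size $b$.
\begin{enumerate}
\item For $i\in I$ and $i'\in I'$, the family $\sK_\mu(z_i,z_{i'})\,T_\mu\otimes T'_\mu$ is natural of degree $a+a'+b+d$, for any order on $I\sqcup I'$ extending the given ones.
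\item For $i\neq i'$ in $I$, the family $\sK_\mu(z_i,z_{i'})\,T_\mu$ is natural of degree $a+b$.
\end{enumerate}
In both cases, if the kernel is dynamic and $i,i'$ lie in different blocks, these blocks are merged and the degree is increased by $\beta$. Both operations preserve convergence.
\end{lemma}

\begin{proof}
We treat (1) with a dynamic kernel and $o<o'$. The proof is symmetric in $i$ and $i'$, and the other cases follow by omitting the variables $x_{o'}$ or $s$ below.

We first prove the statement with ``natural of degree $a$'' replaced by $\cO(\mu^a)$ throughout. A joint configuration $\bar q$ consists of $q\in Q_I$, $q'\in Q_{I'}$ and the time $s$ between the first elements of the two merged blocks. The product acts on $\Phi$ by applying $T'_\mu$ and then $T_\mu$ to $\int\sK_\mu\Phi\,ds$. By the triangle inequality,
\[
1+\frac{|\bar q|+d(x_o,x_{o'})+|s|^{1/\beta}}\mu\lesssim\Big(1+\frac{|q|}\mu\Big)\Big(1+\frac{|q'|}\mu\Big)\Big(1+\frac{|z_i-z_{i'}|}\mu\Big)\;.
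\]
We apply the three bounds with the exponent $\ell+d+\beta+2$. This absorbs the weight of $\Phi$ and leaves the factor $(1+d(x_o,x_{o'})/\mu)^{-d-1}(1+|s|^{1/\beta}/\mu)^{-\beta-1}$. Its integral over $x_{o'}$ and $s$ is of order $\mu^{d+\beta}$, as required.

We may therefore replace each factor by a single term of its expansion, with coefficients $S$, $S'$ and $\sK^j$. Fix $p$ above $x_o$, write $x_{o'}=\exp_{x_o}(\mu py)$ and $s=\mu^\beta\bar s$, and let $p'$ be the parallel transport of $p$ to $x_{o'}$. Let $W=(w,w',y,\bar s)$, where $w$ and $w'$ are the variables of $S$ and $S'$. By rapid decay, inserting a smooth cutoff to $|W|\le\mu^{-1/4}$ creates an error $\cO(\mu^N)$ for every $N$. In this region we express the following quantities in the chart at $p$:
\begin{itemize}
\item the rescaled coordinates of $\bar q$, and the argument of $\sK^j$;
\item the matrices which change the trivialisations, and the volume density at $x_{o'}$;
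\item the values of $J$ at $p'$ and at the base point of $\sK^j$.
\end{itemize}
All of these are smooth in $\mu$ up to $\mu=0$. Solving the equations for geodesics and parallel transport in power series and using (N), we see that their Taylor coefficients of order $j$ in $\mu$ are polynomials in $W$. The coefficients of these polynomials are universal local expressions of weight $j$, or, in the last item, of weight $j$ more than the component in question. The Taylor remainders of order $N$ and their derivatives in $W$ are bounded by $\mu^N$ times a polynomial in $W$.

At $\mu=0$ the first item consists of a linear isomorphism of $W$ and of the linear function $z_i-z_{i'}$. For $|W|\le\mu^{-1/4}$ it stays within bounded distance of these values. We can thus apply Taylor's formula in $\mu$ to the test function, to $\sK^j$ and to $S'(J(p'))$, while retaining the decay of $\sK^j$. By the estimate in the first part of the proof, with $N$ more derivatives and a larger $\ell$, the remainder gains a factor $\mu^N$.

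After removing the cutoff in $W$ again, each Taylor coefficient is a universal local expression of the right weight. It is a finite sum of distributions obtained as follows. Take $S\otimes S'\otimes1$, possibly with $S'$ differentiated in $A_\beta$. Multiply it by a polynomial and a derivative of $\sK^j$, change variables linearly, and differentiate. These distributions are bounded, by the same estimate in Euclidean space. All operations used are sequentially continuous, so convergence is preserved.
\end{proof}

\subsection{Integration over scales}
For a distribution $S$ we set $\Pi_kS(\varphi)=S(w^k)\,\partial^k\varphi(0)/k!$. If $\dot T_\mu$ is natural of degree $a$ with coefficients $S^j_\mu$, its \emph{local part} is
\begin{equation}\label{eq:loc}
\Loc\dot T_\mu=\sum_{j,k\,:\,a+j+|k|<0}\mu^{a+j}\Op_\mu(\Pi_kS^j_\mu)\;.
\end{equation}
It acts by $\Phi\mapsto\sum_k\int_M\langle\ell_{k,\mu}(J(p)),\partial^k\Phi_p(0)\rangle\,dx$, where
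\begin{equation}\label{eq:ell}
\ell_{k,\mu}=\frac1{k!}\sum_{j\,:\,a+j+|k|<0}\mu^{a+j+|k|}S^j_\mu(w^k)\;.
\end{equation}
Note that $\partial^k\Phi_p(0)$ is a symmetrised covariant derivative of $\Phi$ on the diagonal.

\begin{lemma}\label{lem:scales}
Let $\dot T_\mu$ be natural of degree $a\notin-\NN$. Then there are $\kappa'>0$ and $r$ such that $|(\dot T_\nu-\Loc\dot T_\nu)(\Phi)|\lesssim\nu^{\kappa'}\|\Phi\|_{\cC^r}$, and
\begin{equation}\label{eq:integrate}
T_\mu=\int_0^\mu(\dot T_\nu-\Loc\dot T_\nu)\frac{d\nu}\nu-\int_\mu^1\Loc\dot T_\nu\frac{d\nu}\nu
\end{equation}
is natural of degree $a$. This operation preserves convergence.
\end{lemma}

\begin{proof}
Let $\mathcal D_qS(\varphi)=S(w\mapsto\varphi(q\cdot w))$, so that $\Op_\nu(S)=\Op_\mu(\mathcal D_{\nu/\mu}S)$. Write $\Pi^j=\sum_{|k|<-a-j}\Pi_k$. The coefficients of $T_\mu$ are
\[
\int_0^\mu\Big(\frac\nu\mu\Big)^{a+j}\mathcal D_{\nu/\mu}(1-\Pi^j)S^j_\nu\,\frac{d\nu}\nu-\sum_{|k|<-a-j}\int_\mu^1\Big(\frac\nu\mu\Big)^{a+j+|k|}\Pi_kS^j_\nu\,\frac{d\nu}\nu\;.
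\]
Let $N_j$ be the smallest element of $\NN$ exceeding $-a-j$. By Taylor's formula and $a\notin-\NN$, the family $q^{-N_j}\mathcal D_q(1-\Pi^j)S^j_\nu$ is bounded for $q\le1$. Hence the first integral is bounded. So are the others, since their exponents are negative.

For $N>-a$ we have $\Pi^j=0$ whenever $j\geq N$. Since $[\Phi]_{\nu;r,\ell}\le[\Phi]_{\mu;r,\ell}$ for $\nu\le\mu$, the remainder $\cO(\nu^{a+N})$ of $\dot T_\nu$ integrates to $\cO(\mu^{a+N})$. The expansions for smaller $N$ follow from this one. The same bounds with $\mu=1$ give the first claim, and the last one follows from dominated convergence.
\end{proof}

\section{Renormalisation of Graphs}\label{sec:graphs}

\subsection{Decomposition of the kernels}
Fix a smooth function $\chi$ which equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. We set
\[
K_{<\mu}(z,z')=\mathbf 1_{t>t'}\,\chi\Big(\frac{t-t'}{\mu^\beta}\Big)e^{-(t-t')\cL}(x,x')\;,\qquad K_\mu=\mu\partial_\mu K_{<\mu}\;,
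\]
as well as $K=K_{<1}$ and $K_{>\mu}=K-K_{<\mu}$.

For $l\geq1$ and $\eps,\eps'\in[0,1]$, let $C$ be the covariance of $\xi_l^\eps$ and $\xi_l^{\eps'}$. The two regularisations may use different functions $\varrho$. Fix $\bar\chi\in\cC_c^\infty(\RR^2)$, even in the first variable and equal to $1$ near $0$, and set
\[
C_{>\mu}=\bar\chi(-i\mu^\beta\partial_t,\mu^2\Delta)\,C\;,\qquad C_{<\mu}=C-C_{>\mu}\;,\qquad C_\mu=\mu\partial_\mu C_{<\mu}\;.
\]
The following proposition is proved in Section~\ref{sec:kernels}.

\begin{prop}\label{prop:kernels}
The kernel $\nabla^kK_\mu$ is dynamic and natural of size $-d-k$. The kernel $C_\mu$ is dynamic or static according to the noise. It is natural of size $2|\xi_l|$, uniformly in $\eps$ and $\eps'$, and all moments of its coefficients vanish. The kernel $C_{>1}$ has bounded derivatives of all orders. As $\eps,\eps'\to0$, both $C_\mu$ and $C_{>1}$ converge to their values at $\eps=\eps'=0$.
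\end{prop}

\subsection{Graphs}
A \emph{graph} $\Gamma$ is a disjoint union of trees together with a pairing of its vertices. Its vertex set $V$ carries a total order which restricts to the depth-first order on each tree. We call the pairs \emph{noise edges}, and each of them carries its own regularisation parameters. Removing an edge from a graph gives a graph, and the elements of $\fT_-$ are graphs.

To a tree edge $e$ we attach $\sK_e=\nabla^{k(e)}K(z_{\rm parent},z_{\rm child})$ and $a_e=-d-k(e)$. To a noise edge of label $l$ we attach $\sK_e=C$ and $a_e=2|\xi_l|$. No indices are contracted. The blocks of $\Gamma$ are its connected components for the dynamic edges. If $\Gamma$ is connected and has $b$ blocks, its degree is
\begin{equation}\label{eq:degree}
|\Gamma|=\sum_ea_e+d(|V|-1)+\beta(|V|-b)\;.
\end{equation}
For $\gamma=(\tau,\pi)$ this agrees with the earlier definition.

\begin{lemma}\label{lem:divergent}
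A connected graph with at least one edge and $|\Gamma|\le0$ either belongs to $\fT_-$ or consists of two vertices and a noise edge.
\end{lemma}

\begin{proof}
If $\Gamma$ consists of one tree, its pairing is non-empty since $\beta>n$. Suppose that it consists of trees $\sigma_1,\ldots,\sigma_N$ with $N\geq2$. Then $b=1$ for dynamic noises and $b=N$ for static ones. In both cases \eqref{eq:degree} gives
\[
|\Gamma|\geq\sum_i|\sigma_i|+(N-1)\fd\;.
\]
By Lemma~\ref{lem:power}(2) we have $|\sigma_i|\geq-\fd/2$, strictly so unless $\sigma_i$ is a single vertex. The right-hand side is therefore positive unless $N=2$ and both trees are single vertices.
\end{proof}

We will only need finitely many graphs. Let $|\Gamma|_\kappa$ be defined like $|\Gamma|$, with $|\xi_l|$ replaced by $|\xi_l|-\kappa$ for $l\geq1$. We take $\kappa>0$ so small that, for all these graphs with at least one edge and all $j\in\NN$, the number $|\Gamma|_\kappa+j$ is non-zero, and is negative exactly when $|\Gamma|+j\le0$. Note that $C_\mu$ is also natural of size $2|\xi_l|-2\kappa$.

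Given smooth tensor fields $c^{\gamma,k}$, we define a distribution on $X^{V_\gamma}$ by
\[
c^\gamma(\Phi)=\sum_{|k|\le-|\gamma|}\int_X\langle c^{\gamma,k},\partial^k\Phi\rangle(z,\ldots,z)\,dz\;,
\]
with no derivative acting on the root. When all regularisation parameters are positive, consider the sum
\begin{equation}\label{eq:forest}
\sum_{\cS}\ \prod_{\gamma\in\cS}c^\gamma\prod_{e\notin\cS}\sK_{e,<\mu}\;.
\end{equation}
Here $\cS$ runs over all families of vertex disjoint subgraphs of $\Gamma$ belonging to $\fT_-$, and $e$ runs over the edges not contained in any of them.

These products are well defined. The noise edges are smooth, and the remaining variables can be integrated out successively, starting from the leaves. Since $e^{-t\cL}$ is bounded on Sobolev spaces, the operators $\nabla^kK_{<\mu}$ and $\nabla^kK_\mu$ are $O(\mu^\beta)$ on smooth functions, with a loss of finitely many derivatives. The kernels $C_{<\mu}$ and $C_\mu$ are $O(\mu^N)$ in $\cC^\infty$ for every $N$, because $\varrho$ is a Schwartz function. This gives the following bound, which is not uniform in $\eps$.
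\begin{itemize}
\item[(S)] A term of \eqref{eq:forest} in which the product over $e$ is not empty is $O(\mu^\beta)\|\Phi\|_{\cC^r}$ on test functions supported in a fixed compact set. The same holds for $\mu\partial_\mu$ of this term.
\end{itemize}

\begin{theorem}\label{thm:graphs}
To every connected graph $\Gamma$ one can associate a natural family $A^\Gamma_\mu$ of degree $|\Gamma|_\kappa$. Its bounds are uniform in the regularisation parameters, and as these tend to $0$ it converges to a limit that does not depend on $\varrho$. For positive parameters $A^\Gamma_\mu$ is given by \eqref{eq:forest}, with smooth tensor fields $c^{\gamma,k}$ that do not depend on $\Gamma$ and have property \textup{(1)} of Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
We proceed by induction on the number of edges, setting $A^\Gamma_\mu=1$ for a single vertex. For a disconnected graph we let $A^\Gamma_\mu$ be the tensor product over its components. For connected $\Gamma$, set
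\begin{equation}\label{eq:graphflow}
\dot A_\mu=\sum_e\sK_{e,\mu}\,A^{\Gamma\setminus e}_\mu\;.
\end{equation}
By Lemma~\ref{lem:edge} and Proposition~\ref{prop:kernels}, this is a convergent natural family of degree $|\Gamma|_\kappa$. We define $A^\Gamma_\mu$ from it by \eqref{eq:integrate}. Lemma~\ref{lem:scales} then gives the bounds and the convergence. The limit is the family obtained from the same recursion at $\eps=0$, which does not involve $\varrho$.

We claim that $\Loc\dot A_\mu=0$ unless $\Gamma\in\fT_-$. By Lemma~\ref{lem:divergent} we only have to consider a single noise edge. In that case the proof of Lemma~\ref{lem:edge} shows that the coefficients of $\dot A_\mu$ are sums of derivatives of polynomial multiples of derivatives of the coefficients of $C_\mu$. All their moments therefore vanish.

Now let the parameters be positive, and let $B_\mu$ be the sum \eqref{eq:forest} without the term $\cS=\{\Gamma\}$. The families $\cS$ which do not contain a given edge $e$ are exactly those of $\Gamma\setminus e$. By induction we thus have $\mu\partial_\mu B_\mu=\dot A_\mu$, and (S) gives $B_\mu=\int_0^\mu\dot A_\nu\,d\nu/\nu$. If $\Gamma\notin\fT_-$, this says that $A^\Gamma_\mu=B_\mu$, as required.

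Let $\Gamma\in\fT_-$. By (S) and the first claim of Lemma~\ref{lem:scales}, $\Loc\dot A_\nu$ is $O(\nu^{\kappa'})$ as a distribution of finite order, for some $\kappa'>0$. We test it against $w^k$ times a function of the root and a cutoff. This shows that the tensor field $\ell_{k,\nu}(J)$ is $O(\nu^{\kappa'})$ in some Sobolev space of negative order on $M$. By \eqref{eq:ell} it is $O(\nu^{|\Gamma|_\kappa})$ in every $\cC^q$. By interpolation it is $O(\nu^{\kappa'/2})$ in every $\cC^q$. Hence
\[
c^{\Gamma,k}=-\int_0^1\ell_{k,\nu}(J)\,\frac{d\nu}\nu
\]
is a smooth tensor field, and \eqref{eq:integrate} reads $A^\Gamma_\mu=B_\mu+c^\Gamma$. This is \eqref{eq:forest}.

The integrand is universal, and we have shown that the integral converges at every value of $J$ that arises from some geometry. Fix a value of $A_\beta$. On the set of such $J$, the polynomials of weight at most $-|\Gamma|-|k|$ form a finite-dimensional space of functions. This space is closed under pointwise limits and so contains $c^{\Gamma,k}$.
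\end{proof}

\begin{remark}
A fixed universal local expression of weight at most $-|\gamma|-|k|$ may be added to $c^{\gamma,k}$. Indeed, the corresponding distribution, viewed as a constant family, is natural of degree $|\gamma|_\kappa$ and can be added to \eqref{eq:integrate}. For a Laplacian this gives a finite-dimensional family of solutions.
\end{remark}

\begin{remark}
Apart from part (4) of Theorem~\ref{thm:main}, the condition $s_l\geq0$ is used only in Lemma~\ref{lem:divergent}. Parts (1)--(3) therefore remain true for noises rougher than white, provided that $|\xi_l|>-\fd$ and that $|\tau|+|\sigma|>-\fd$ for all trees $\tau,\sigma$ that are not both single vertices. Conditions of this type are also imposed in flat space \cite{CH16}.
\end{remark}

\section{Stochastic Estimates}\label{sec:stochastic}

Let $c^\gamma_\eps$ be the counterterms of Theorem~\ref{thm:graphs} with all parameters equal to $\eps$. For a tree $\tau$ with root $o$ we define a random distribution on $X^{V_\tau}$ by
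\begin{equation}\label{eq:Xi}
\Xi^\tau_{\eps,\mu}=\sum_{\cS}\ \prod_{\gamma\in\cS}c^\gamma_\eps\prod_{e\notin\cS}\nabla^{k(e)}K_{<\mu}\prod_{v\text{ unpaired}}\xi^\eps_{l(v)}(z_v)\;.
\end{equation}
Here $\cS$ runs over the families of vertex disjoint subtrees of $\tau$, each equipped with a pairing that makes it an element of $\fT_-$. This distribution is supported on configurations with $0\le t_o-t_v\le(|V_\tau|-1)\mu^\beta$ for all $v$. Splitting each kernel at a scale $\mu_0$ gives
\begin{equation}\label{eq:split}
\Xi^\tau_{\eps,\mu}=\sum_A\ \prod_{e\in A}\nabla^{k(e)}(K_{<\mu}-K_{<\mu_0})\bigotimes_{\sigma}\Xi^\sigma_{\eps,\mu_0}\;,
\end{equation}
where $A$ runs over the sets of edges of $\tau$, and $\sigma$ over the components of $\tau\setminus A$.

Given $\bar\kappa>0$, $r\in\NN$ and $T_0>0$, we set
\[
\|\Xi^\tau\|=\sup_{\mu\le1}\ \sup_\Phi\ \mu^{\bar\kappa-|\tau|-d-\beta}|\Xi^\tau_\mu(\Phi)|\;.
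\]
The supremum runs over all $\Phi$ with $\mu^{|k|}|\partial^k\Phi|\le1$ for $|k|\le r$ whose support in the variable $z_o$ lies in a ball of radius $\mu$ centred in $[-T_0,T_0]\times M$.

\begin{prop}\label{prop:stochastic}
For every $\tau$ and $\bar\kappa$ there is an $r$ such that, for all $T_0$ and $p<\infty$, the family $\Xi^\tau_\eps$ converges in $L^p$ for this norm as $\eps\to0$. The limit does not depend on $\varrho$.
\end{prop}

\begin{proof}
We expand $\mathbb E[\Xi^\tau_{\eps,\mu}\otimes\Xi^\tau_{\eps',\mu}]$ by Wick's theorem. Combined with the pairings in $\cS$, this produces a sum over the pairings $\pi$ of all vertices with non-zero label in $\tau\sqcup\tau$. Call the resulting graphs $\Gamma_\pi$. Every subgraph of $\Gamma_\pi$ belonging to $\fT_-$ lies in one of the two copies of $\tau$. Writing $C=C_{<\mu}+C_{>\mu}$ on the noise edges outside of $\cS$ and using Theorem~\ref{thm:graphs}, we obtain
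\begin{equation}\label{eq:moment}
\mathbb E[\Xi^\tau_{\eps,\mu}\otimes\Xi^\tau_{\eps',\mu}]=\sum_\pi\sum_{A\subset\pi}\ \prod_{e\in A}C_{e,>\mu}\cdot A_\mu^{\Gamma_\pi\setminus A}\;.
\end{equation}

Call $\Phi$ a \emph{box function} if it is supported in a product of balls of radius $\mu$ and satisfies $\mu^{|k|}|\partial^k\Phi|\le1$ for $|k|\le r$. Let $\mathsf d$ be the diameter of the set of centres of these balls. We test \eqref{eq:moment} against $\Phi\otimes\Phi$.

Integrating Proposition~\ref{prop:kernels} over scales gives $\mu^{|k|}|\partial^kC_{e,>\mu}|\lesssim\mu^{a_e-2\kappa}$. A component $\Gamma$ of $\Gamma_\pi\setminus A$ with $b$ blocks contributes $\mu^{|\Gamma|_\kappa+d+\beta b}$, since its root and the times of its blocks are confined by the support of $\Phi$. By \eqref{eq:degree}, this amounts to $\mu^{d+\beta}$ for each vertex and, up to $\kappa$, to $\mu^{a_e}$ for each edge. Moreover, each copy of $\tau$ lies in a single block, which provides decay in $\mathsf d$. For every $\ell$ we thus find an $r$ such that, uniformly in $\eps$,
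\begin{equation}\label{eq:box}
\mathbb E|\Xi^\tau_{\eps,\mu}(\Phi)|^2\lesssim\mu^{2(|\tau|+d+\beta-\kappa|V_\tau|)}(1+\mathsf d/\mu)^{-2\ell}\;.
\end{equation}
For fixed $\mu$ and $\Phi$, the right-hand side of \eqref{eq:moment} converges as $\eps,\eps'\to0$ to a limit independent of the two functions $\varrho$. Hence $\Xi^\tau_{\eps,\mu}(\Phi)$ converges in $L^2$ to a limit independent of $\varrho$. By hypercontractivity, both statements extend to all moments.

The rest is a Kolmogorov argument. For dyadic $\mu$, cover $X$ by balls of radius comparable to $\mu$ with bounded overlap. On each product of such balls, expand test functions in Fourier series. After increasing $r$, the supremum over box functions is then bounded by a sum, with summable weights, of values at countably many fixed box functions. Only polynomially many products of balls in $1/\mu$ meet the support of $\Xi^\tau_\mu$ with $|t_o|\le T_0+1$. We bound the suprema over these and over dyadic $\mu$ by $\ell^p$ sums with $p$ large, and use dominated convergence. This gives convergence in $L^p$ for the norm
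\[
\sup_{\mu\text{ dyadic}}\ \sup_{\Phi\text{ box}}\ \mu^{\bar\kappa-|\tau|-d-\beta}(1+\mathsf d/\mu)^\ell|\Xi^\tau_\mu(\Phi)|\;,
\]
for any $\bar\kappa>\kappa|V_\tau|$.

For general $\mu$ we use \eqref{eq:split} with a dyadic $\mu_0\in[\mu/2,\mu]$. The kernels in it are $\cO(\mu^{-d-k(e)})$, so the same convergence holds for all $\mu$, with $r$ and $\bar\kappa$ multiplied by $|V_\tau|$. Finally, for $\ell$ large we can sum over the boxes with a fixed root. Since $\kappa$ is arbitrarily small, this proves the claim.
\end{proof}

\section{Solutions to the Renormalised Equation}\label{sec:solutions}

Until the proof of Theorem~\ref{thm:main} this section is deterministic. We fix $\eps>0$ and a realisation of the noise, and we drop the index $\eps$. All constants depend on these only through a bound $\mathcal N$ on $\|v_0\|_{\cC^\eta}$ and on the norms $\|\Xi^\tau\|$, unless stated otherwise.

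Choose $\delta_l\in(0,\bar\delta_l)$ such that no sum of these numbers equals $-\alpha$ and such that
\[
\delta_*:=\min\{\delta_l:G_l\text{ depends on }\bu\}>-\eta\;.
\]
Set $\fw(\tau)=\sum_v\delta_{l(v)}$ and $\bar\kappa=\min_l(\bar\delta_l-\delta_l)$. Let $\fT$ be the finite set of trees with $\fw(\tau)\le\beta-\alpha+1$. It contains the single vertices and all trees underlying $\fT_-$. Let $n_0$ be the maximal number of vertices in $\fT$. We take $r$ as in Proposition~\ref{prop:stochastic} for all $\tau\in\fT$, and $T_0$ large enough to contain the times that occur below.

\subsection{The effective force}
For a smooth section $\phi$, write $\boldsymbol\phi=(\phi,\ldots,\nabla^n\phi)$ and set
\[
\cF^\tau_\mu[\phi](\psi)=\frac1{\tau!}\,\Xi^\tau_\mu\Big(\psi(z_o)\bigotimes_v\Upsilon_v(\boldsymbol\phi(z_v))\Big)\;,\qquad\cF_\mu=\sum_{\tau\in\fT}\cF^\tau_\mu\;,
\]
with indices contracted along the edges. Arguing as for (S), we see that $\cF_\mu[\phi]$ is smooth and that $\cF_\mu[\phi]-\cF^\eps[\phi]=O(\mu^\beta)$ locally uniformly, with a constant depending on $\eps$.

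Differentiating \eqref{eq:split} at $\mu=\mu_0$ gives a sum over the ways of cutting one edge of $\tau$. Conversely, a tree can be grafted onto a vertex $v$ in $q_v+1$ positions. These all give the same contribution, which accounts for the factor $1/\tau!$. Therefore
\begin{equation}\label{eq:flow}
\mu\partial_\mu\cF_\mu[\phi]=D\cF_\mu[\phi]\,K_\mu\cF_\mu[\phi]-\cH_\mu[\phi]\;.
\end{equation}
Here $\cH_\mu$ is the sum of $D\cF^\tau_\mu K_\mu\cF^\sigma_\mu$ over all $\tau,\sigma\in\fT$ with $\fw(\tau)+\fw(\sigma)>\beta-\alpha+1$.

A \emph{test function of scale $\mu$} is supported in a ball of radius $\mu$ and satisfies $\mu^{d+\beta+|k|}|\partial^k\psi|\le1$ for $|k|\le r$. Let $\|f\|_{\mu;[t,t']}$ be the supremum of $|f(\psi)|$ over those supported in $[t,t']\times M$. We also set
\[
|\phi|_{\mu,a;[t,t']}=\max_{|k|\le r+n}\mu^{(|k|-a)\vee0}\sup_{[t,t']\times M}|\partial^k\phi|\;,\qquad\|f\|_{(a)}=\sup_{\mu\le1}\mu^{\beta-a}\|f\|_\mu\;,
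\]
and omit the interval when it plays no role.

\begin{lemma}\label{lem:bounds}
The following bounds hold for $0<\nu\le\mu\le1$.
\begin{enumerate}
\item We have $\|f\|_{\mu;[t,t']}\lesssim\|f\|_{\nu;[t,t']}$ and $|\phi|_{\mu,\alpha}\le\mu^{-\alpha}|\phi|_{\mu,0}$.
\item We have $|K_\mu f|_{\mu,0;[t,t'+\mu^\beta/2]}\lesssim\mu^\beta\|f\|_{\mu;[t-\mu^\beta,t']}$. For $a\notin\NN$ we have $|K_{>\mu}f|_{\mu,a}\lesssim\|f\|_{(a)}$.
\item For $q\geq0$ and $|\phi|_{\mu,\alpha}$ bounded,
\[
\|D^q\cF^\tau_\mu[\phi](h_1,\ldots,h_q)\|_{\mu;[t,t']}\lesssim\|\Xi^\tau\|\,\mu^{\alpha-\beta+\fw(\tau)}\prod_i|h_i|_{\mu,\alpha}\;,
\]
where the norms of $\phi$ and $h_i$ are taken over $[t-n_0\mu^\beta,t'+\mu^\beta/2]$. For $q\geq1$ the left-hand side vanishes unless $\fw(\tau)\geq\delta_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (1) follows from a partition of unity and the second from the definitions. For (2), note that $K_\mu=\cO(\mu^{-d})$ is supported on time differences in $[\mu^\beta/2,\mu^\beta]$. We decompose it into test functions of scale $\mu$, and then integrate over scales.

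For (3), we have $\mu^{|j|}|\partial^j\nabla^k\phi|\lesssim\mu^{(\alpha-k)\wedge0}$ and hence $\mu^{|j|}|\partial^j\Upsilon_v(\boldsymbol\phi)|\lesssim\mu^{\deg\Upsilon_v}$. The same bound, multiplied by the norms of the $h_i$, holds for the derivatives in the directions $h_i$. By the support property of $\Xi^\tau_\mu$, we may cut these functions off smoothly outside of the stated interval. The claim now follows from Lemma~\ref{lem:power}(1) and the choice of $\bar\kappa$.
\end{proof}

\subsection{The stationary part}
We define
\begin{equation}\label{eq:Y}
\bar f=\sum_{\fw(\tau)<-\alpha}\cF^\tau_1[0]\;,\qquad Y=K\bar f\;.
\end{equation}

\begin{lemma}\label{lem:Y}
We have $\|\bar f\|_{(\alpha)}\lesssim1$ on bounded time intervals. There is a $\theta\in(\eta\vee0,\beta)$ such that, whenever $|v|_{\mu,\eta}$ is bounded,
\begin{equation}\label{eq:direct}
\|\bar f-\cF_\mu[K_{>\mu}\bar f+v]\|_\mu\lesssim\mu^{\theta-\beta}\;,
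\end{equation}
with time intervals as in Lemma~\ref{lem:bounds}(3). In these norms, both quantities are locally Lipschitz functions of $(\Xi^\tau)_{\tau\in\fT}$ and $v$.
\end{lemma}

\begin{proof}
If $\alpha>0$, then $\bar f=0$, and Lemma~\ref{lem:bounds}(3) gives the claim for $\theta\le\alpha+\min_l\delta_l$. Let $\alpha<0$, so that the $G_l$ are polynomials.

Multiply each $\cF^\tau_\mu$ by $\lambda^{\fw(\tau)}$, for a formal parameter $\lambda$, and discard all powers of $\lambda$ with exponent greater than $-\alpha$. Then $\bar f$ becomes $\sum_\fw\lambda^\fw f^\fw$ and $\cH_\mu$ disappears. By \eqref{eq:flow}, the series $Z_\mu=\cF_\mu[K_{>\mu}\bar f]-\bar f$ satisfies
\[
\mu\partial_\mu Z_\mu=D\cF_\mu[K_{>\mu}\bar f]\,K_\mu Z_\mu\;,\qquad Z_1=0\;.
\]
Since $D\cF_\mu$ raises the exponent of $\lambda$, it follows by induction on the exponent that $Z_\mu=0$.

The coefficient of $\lambda^\fw$ in $\cF_\mu[K_{>\mu}\bar f]$ is a finite linear combination of terms
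\begin{equation}\label{eq:terms}
D^q\cF^\tau_\mu[0](K_{>\mu}f^{\fw_1},\ldots,K_{>\mu}f^{\fw_q})\;,\qquad\fw(\tau)+\sum_i\fw_i=\fw\;.
\end{equation}
Suppose that $\|f^{\fw_i}\|_{(\alpha+\fw_i)}\lesssim1$. Since $\alpha+\fw_i<0$, Lemma~\ref{lem:bounds}(2) gives $|K_{>\mu}f^{\fw_i}|_{\mu,\alpha}\lesssim\mu^{\fw_i}$. The norm $\|\cdot\|_\mu$ of \eqref{eq:terms} is then of order $\mu^{\alpha-\beta+\fw}$. Using $Z_\mu=0$, we conclude by induction that $\|f^\fw\|_{(\alpha+\fw)}\lesssim1$ for all $\fw<-\alpha$.

Now set $\lambda=1$. The difference $\cF_\mu[K_{>\mu}\bar f]-\bar f$ consists of the finitely many terms \eqref{eq:terms} with $\fw>-\alpha$. This gives \eqref{eq:direct} for $v=0$ and $\theta>0$ small. The effect of $v$ is $\int_0^1D\cF_\mu[K_{>\mu}\bar f+av]\,v\,da$, which is of order
\[
\mu^{\alpha-\beta+\delta_*}|v|_{\mu,\alpha}=\mu^{\eta+\delta_*-\beta}|v|_{\mu,\eta}\;.
\]
Since $\eta+\delta_*>0$, this proves \eqref{eq:direct}. The Lipschitz bounds follow from the same estimates, by linearity in $\Xi^\tau$ and Lemma~\ref{lem:bounds}(3) with one more derivative.
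\end{proof}

\subsection{Short time estimates}

\begin{prop}\label{prop:pathwise}
For every $\mathcal N$ there is a $T>0$ such that the solution of \eqref{eq:renormalised} exists on $[0,T]$. For two sets of data bounded by $\mathcal N$, possibly with different $\eps$ and $\varrho$, the sections $v=u-Y$ satisfy
\[
\sup_{t\le T}\|v(t)-v'(t)\|_{\cC^\eta}\lesssim\|v_0-v_0'\|_{\cC^\eta}+\max_{\tau\in\fT}\|\Xi^\tau-\Xi'^\tau\|\;.
\]
\end{prop}

\begin{proof}
\emph{Step 1: continuation.} By Lemma~\ref{lem:power}(3), the equation has a unique maximal smooth solution, which continues as long as $u,\ldots,\nabla^{\beta-1}u$ stay bounded. We claim that a bound on $u$ in $\cC^\alpha$ suffices. Each monomial of $\cF^\eps$ satisfies $\sum_i(k_i-\alpha)<\bar\beta-\alpha$ for some $\bar\beta\in(\beta-1,\beta)$. Interpolating between $\cC^\alpha$ and $\cC^{\bar\beta}$ gives $\|\cF^\eps[u]\|_\infty\lesssim1+\|u\|_{\cC^{\bar\beta}}^a$ with $a<1$. On the other hand, $\sup_t\|u\|_{\cC^{\bar\beta}}\lesssim1+\sup_t\|\cF^\eps[u]\|_\infty$. The constants here depend on $\eps$, but this proves the claim.

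\emph{Step 2: the remainder.} Let $T\le\frac12$ lie in the interval of existence, and set $f=\mathbf 1_{(0,T)}(\cF^\eps[u]-\bar f)$. On $[0,T]$ we have $u=K(\bar f+f)+h$, where
\[
h(t)=e^{-t\cL}v_0-\int_0^te^{-(t-s)\cL}\big((\partial_s+\cL)Y-\bar f\big)(s)\,ds\;.
\]
The operator $(\partial_t+\cL)K-1$ has a smooth kernel. Hence $h$ is bounded in $\cC^\eta$, and $|h|_{\mu,\eta;[\mu^\beta,2]}\lesssim1$. Set
\[
\phi_\mu=K_{>\mu}(\bar f+f)+h\;,\qquad R_\mu=\bar f+f-\cF_\mu[\phi_\mu]\;.
\]
With $c_1=n_0+1$, $c_2=2c_1$ and $\vartheta=(\beta+1-\theta)/\beta$, we define
\[
\cR_i=\sup_{\mu}\ \sup_{c_i\mu^\beta\le t\le T}\ \mu^{-1}t^\vartheta\|R_\mu\|_{\mu;[t,T]}\;.
\]
For times in $[\mu^\beta,T]$ we have $\phi_\mu=u-K_{<\mu}\cF^\eps[u]$. It follows that $R_\mu=O(\mu^\beta)$ on $[c_1\mu^\beta,T]$, with a constant depending on $\eps$ and $u$. In particular $\cR_1$ and $\cR_2$ are finite. Using \eqref{eq:flow} and $\mu\partial_\mu\phi_\mu=-K_\mu(\bar f+f)$, we obtain on $[c_2\mu^\beta,T]$
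\begin{equation}\label{eq:remainder}
R_\mu=\int_0^\mu\big(\cH_\nu[\phi_\nu]+D\cF_\nu[\phi_\nu]\,K_\nu R_\nu\big)\frac{d\nu}\nu\;.
\end{equation}

\emph{Step 3: a priori bounds.} Assume that $\|f\|_{(\eta)}\le1$. Then $|\phi_\mu|_{\mu,\alpha}\lesssim1$ for times in $[\mu^\beta,2]$, and \eqref{eq:direct} gives
\begin{equation}\label{eq:fR}
\|f-R_\mu\|_{\mu;[c_1\mu^\beta,T]}\lesssim\mu^{\theta-\beta}\;.
\end{equation}
Let $\nu\le\mu$ and $t\geq c_2\mu^\beta$, so that $t-c_1\nu^\beta\geq t/2\geq c_1\nu^\beta$. By Lemma~\ref{lem:bounds},
\[
\|\cH_\nu[\phi_\nu]\|_{\nu;[t,T]}\lesssim\nu\;,\qquad\|D\cF_\nu[\phi_\nu]K_\nu R_\nu\|_{\nu;[t,T]}\lesssim\nu^{\delta_*}\|R_\nu\|_{\nu;[t/2,T]}\;.
\]
We insert this into \eqref{eq:remainder}, using Lemma~\ref{lem:bounds}(1) and $\mu^\beta\le T$. For $c_1\mu^\beta\le t\le c_2\mu^\beta$ we use \eqref{eq:fR} instead. This yields
\begin{equation}\label{eq:loop1}
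\cR_2\lesssim1+T^{\delta_*/\beta}\cR_1\;,\qquad\cR_1\lesssim1+\cR_2+\|f\|_{(\theta)}\;.
\end{equation}

By \eqref{eq:fR} we also have $\|f\|_{\nu;[c_2\nu^\beta,T]}\lesssim(1+\cR_2)\nu^{\theta-\beta}$ for every $\nu$. Let $\psi$ be any test function of scale $\mu$. We decompose it on $(0,T)\times M$ into pieces of dyadic scales $\nu\lesssim\mu\wedge T^{1/\beta}$, where $\nu^\beta$ is a small multiple of the minimum of $\mu^\beta$ and the distance to $\{0,T\}$. There are $O((\mu/\nu)^d)$ pieces of scale $\nu$, and each is $O((\nu/\mu)^{d+\beta})$ times a test function of scale $\nu$ supported in $[c_2\nu^\beta,T]$. Since $\theta>0$, summing over $\nu$ gives
\[
\|f\|_\mu\lesssim(1+\cR_2)(\mu\wedge T^{1/\beta})^\theta\mu^{-\beta}\;.
\]
With $\theta'=(\theta-\eta\vee0)/\beta>0$, this implies
\begin{equation}\label{eq:loop2}
\|f\|_{(\theta)}\lesssim1+\cR_2\;,\qquad\|f\|_{(\eta)}\lesssim T^{\theta'}(1+\cR_2)\;.
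\end{equation}

If $T$ is small in terms of $\mathcal N$, then \eqref{eq:loop1} and \eqref{eq:loop2} give $\cR_1+\|f\|_{(\theta)}\lesssim1$ and $\|f\|_{(\eta)}\le\frac12$. Since $f$ is a bounded function, $\|f\|_{(\eta)}$ is continuous in $T$ and tends to $0$ with $T$. The assumption $\|f\|_{(\eta)}\le1$ therefore holds for all such $T$ in the interval of existence. By Lemma~\ref{lem:bounds}(2), $v=Kf+h$ is then bounded in $\cC^\eta$. By Step~1 the solution exists up to a time depending only on $\mathcal N$.

\emph{Step 4: differences.} Let $\mathsf e_0$ be the distance between the two sets of data, and let $\mathsf e=\mathsf e_0+\|f-f'\|_{(\eta)}$. Then $|\phi_\mu-\phi'_\mu|_{\mu,\alpha}\lesssim\mathsf e$ for times in $[\mu^\beta,2]$. By Lemma~\ref{lem:Y}, the bound \eqref{eq:fR} holds for the differences with an additional factor $\mathsf e$.

Subtract the two equations \eqref{eq:remainder}. By Lemma~\ref{lem:bounds}(3) and Step~3, all terms other than $D\cF_\nu K_\nu(R_\nu-R'_\nu)$ are of order $\mathsf e\,\nu\,t^{-\vartheta}$. Hence \eqref{eq:loop1} and \eqref{eq:loop2} hold for $R-R'$ and $f-f'$, with $1$ replaced by $\mathsf e$. For $T$ small we obtain $\|f-f'\|_{(\theta)}\lesssim\mathsf e$ and $\|f-f'\|_{(\eta)}\lesssim T^{\theta'}\mathsf e$. Decreasing $T$ once more gives $\mathsf e\lesssim\mathsf e_0$, and the claim follows.
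\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is contained in Theorem~\ref{thm:graphs}. We define $Y_\eps$ by \eqref{eq:Y}. Part (2) then follows from Proposition~\ref{prop:stochastic} and Lemma~\ref{lem:Y}.

For (3), let $\mathcal N$ be the smallest integer exceeding by at least $1$ the norms of $v_0$ and of the limits in Proposition~\ref{prop:stochastic}. With probability tending to $1$, the data at $\eps$ are bounded by $\mathcal N$. Proposition~\ref{prop:pathwise} then shows that $u_\eps-Y_\eps$ is Cauchy in probability. It also compares different choices of $\varrho$ and $v_0^\eps$, which therefore give the same limit.

For (4) we may assume that $\alpha<0$. Since $\delta_*>-\alpha$, the section $Y_\eps$ is a sum of terms $K(G_l\xi_l^\eps)$ with $G_l$ independent of $\bu$. At time $0$, such a term acts on a test function $\psi$ on $M$ as $\xi^\eps_l(\Psi)$, where $\Psi(t)=\mathbf 1_{t<0}\chi(-t)G_l^*e^{t\cL^*}\psi$. For $l\geq1$ we have $m_l\lesssim(1+|\lambda|)^{-s_l}$. The variance is thus bounded by
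\[
\int\|\Psi(t)\|_{H^{-s_l}}^2\,dt\qquad\text{or}\qquad\Big\|\int\Psi(t)\,dt\Big\|^2_{H^{-s_l}}
\]
in the dynamic and the static case respectively. By parabolic regularity, both are $O(\|\psi\|^2_{H^{-a}})$ with $a=|\xi_l|+\beta+d/2$. If $\psi$ is an $L^1$-normalised test function of scale $\mu$, this is $O(\mu^{2\alpha'})$ for every $\alpha'<0\wedge(|\xi_l|+\beta)$, and in particular for some $\alpha'>\alpha$. For fixed $\psi$, the spectral theorem gives convergence in $L^2$. The Kolmogorov argument of Proposition~\ref{prop:stochastic} now gives convergence in $\cC^\alpha$.
\end{proof}

\section{Concrete Applications}\label{sec:examples}

In this section $\cL=\Delta$ and there is a single noise $\xi$. By Lemma~\ref{lem:power}(2), a tree with an edge satisfies $|\tau|>|\xi|$. In an element of $\fT_-$ all noises are therefore paired, so that their number is even and $|\gamma|=|\tau|$.

\subsection{The $\Phi^4(E)$ equation}

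\begin{theorem}
Let $\xi$ be an $E$-valued noise as in Assumption~\ref{ass:noise} with $-3<|\xi|\le-2$, and let $\alpha\in(-1,|\xi|+2)$. There are constants $C_\eps$, depending only on $d$, the rank of $E$, $\varrho$ and the function $m_1$, such that Theorem~\ref{thm:main} applies to
\[
\partial_tu_\eps+\Delta u_\eps=-|u_\eps|^2u_\eps+C_\eps u_\eps+\xi^\eps\;.
\]
\end{theorem}

\begin{proof}
Let $\alpha_*=|\xi|+2\in(-1,0]$. Consider a tree in $\fT_-$ with $a$ cubic vertices whose counterterm has degree $q$ in $u$. It has $2a+1-q\geq2$ noises and $3a-q$ edges. Hence $q$ is odd and
\[
|\tau|=(a-1)(2+2\alpha_*)+(3-q)\alpha_*\;.
\]
If $q\geq3$, then $a\geq2$ and $|\tau|>0$, which is excluded. So $q=1$ and $|\tau|>-2$. By Corollary~\ref{cor:laplace}, the counterterm is a constant linear function of $(u,\nabla u)$, equivariant under the orthogonal groups of $TM$ and $E$. It is therefore a multiple of $u$.
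\end{proof}

This includes the $\Phi^4_3(E)$ equation, where $\delta=2\alpha+2$ and part (4) of Theorem~\ref{thm:main} allows initial data in $\cC^\alpha$ for $\alpha>-2/3$. It also includes every dynamic noise with $s_1\in(0,1]$ on a manifold of dimension $4$.

\subsection{Equations of KPZ and PAM type}

\begin{theorem}
Let $\xi$ be as in Assumption~\ref{ass:noise} with $|\xi|>-2$, and let $A$ and $f$ be smooth. Then Theorem~\ref{thm:main} applies to
\[
\partial_tu+\Delta u=A(u)(\nabla u,\nabla u)+f(u)\xi
\]
with any $\alpha\in(0,1\wedge(|\xi|+2))$, and all $c^{\gamma,k}_\eps$ are the constant tensors of the flat torus.
\end{theorem}

\begin{proof}
Assumption~\ref{ass:sub} holds, and Lemma~\ref{lem:power}(1) gives $|\tau|>\alpha-2>-2$ for all trees. We conclude by Corollary~\ref{cor:laplace}.
\end{proof}

\subsection{The $\phi^3_5$ equation}

\begin{theorem}
Let $d=5$, let $\xi$ be scalar space-time white noise, and let $\alpha\in(-2,-3/2)$. There are constants $a_\eps$, $b_\eps$ and $c_\eps$, independent of $M$, such that Theorem~\ref{thm:main} applies to
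\[
\partial_tu_\eps+\Delta u_\eps=u_\eps^2+a_\eps+b_\eps\Scal+c_\eps u_\eps+\xi^\eps\;.
\]
\end{theorem}

\begin{proof}
A tree in $\fT_-$ with $a$ quadratic vertices and degree $q$ in $u$ has $a+1-q\geq2$ noises and $2a-q$ edges. Hence $|\tau|=(a+3q-7)/2\geq2q-3$, and $q\le1$. If $q=1$, then $|\tau|\geq-1$ and we obtain a multiple of $u$ as before. If $q=0$, the counterterm is an invariant polynomial in the curvature of weight at most $3$. The only such polynomials are the linear combinations of $1$ and $\Scal$.
\end{proof}

\section{Expansions of Heat Kernels}\label{sec:kernels}

It remains to prove Proposition~\ref{prop:kernels}. We use the classical parametrix construction, c.f.\ \cite{Gil95}.

\begin{proof}[Proof of Proposition~\ref{prop:kernels}]
Fix $p$ above the source point $x'$. By (N), the Taylor expansion of $\cL$ in the chart at $p$ is $\sum_{j\geq0}\cL_j$. Here $\cL_j$ has polynomial coefficients, is homogeneous of degree $j-\beta$ under dilations, and is a universal local expression of weight $j$. The operator $\cL_0$ has constant coefficients. Let $h^0_t$ be its heat kernel, and set
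\[
h^j_t=-\sum_{i=1}^j\int_0^te^{-(t-s)\cL_0}\cL_ih^{j-i}_s\,ds\;.
\]
The Fourier transform of $h^j_t$ and all of its derivatives are bounded by polynomials times $e^{-ct|\zeta|^\beta}$. Hence $h^j_1$ is a Schwartz function, and it is a universal local expression of weight $j$. By scaling, $h^j_t(v)=t^{(j-d)/\beta}h^j_1(t^{-1/\beta}v)$.

Multiply $\sum_{j<N}h^j_t$ by the cutoff in $v$. The result tends to the identity as $t\to0$. It solves the heat equation for $\cL$ up to an error whose derivatives of scaled order $q$ in $(t,x,x')$ are $O(t^{(N-d-\beta-q)/\beta})$. By Duhamel's formula and the boundedness of $e^{-t\cL}$ on Sobolev spaces, it differs from the heat kernel by any prescribed power of $t$, in any prescribed $\cC^q$ norm, once $N$ is large enough. Since $M$ is compact, the weights $(1+d(x,x')/\mu)^\ell$ only cost a power of $\mu$. Thus $e^{-s\mu^\beta\cL}$ has the required expansion, smoothly in $s\in[\frac12,1]$. Since
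\[
K_\mu=-\beta s\chi'(s)\,e^{-s\mu^\beta\cL}\;,\qquad s=(t-t')/\mu^\beta\;,
\]
the kernel $K_\mu$ is natural of size $-d$. Applying $\nabla^k$ in the chart and using (N) once more gives the claim for $\nabla^kK_\mu$.

The functions $\varrho(\eps^\beta\omega,\eps^2\lambda)$ satisfy \eqref{eq:symbol} with $s_l=0$, uniformly in $\eps$, and converge to $1$ locally in $\cC^\infty$. Therefore
\[
C_\mu=\mu^{2s_l}f(-i\mu^\beta\partial_t,\mu^2\Delta)\;,
\]
where $f$ ranges over a bounded subset of $\cC_c^\infty(\RR^2)$, vanishes near the origin, and converges as $\eps,\eps'\to0$ for fixed $\mu$. Taking the Fourier transform of $e^\lambda f$ in $\lambda$, we can write
\[
f(\omega,\lambda)=\int_\RR\hat f(\omega,y)\,e^{-(1-iy)\lambda}\,dy
\]
with $\hat f$ bounded in Schwartz space.

We apply the construction above to the operator $(1-iy)\Delta$ at time $\mu^2$. The Fourier transforms of the coefficients are polynomials in $(y,\zeta)$ times $e^{-(1-iy)|\zeta|^2}$, and the semigroup is a contraction on Sobolev spaces. All bounds are thus polynomial in $y$ and can be integrated against $\hat f$. In the dynamic case the time variable contributes a Schwartz function of $(t-t')/\mu^\beta$ and a factor $\mu^{-\beta}$. In the static case we set $\omega=0$. Hence $C_\mu$ is natural of size $2s_l-\fd=2|\xi_l|$, and it converges.

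The Fourier transforms of its coefficients are finite sums of polynomials in $\zeta$ times $(\partial_\lambda^if)(\omega,|\zeta|^2)$. They vanish near the origin, so all moments of the coefficients vanish. Finally, $C_{>1}$ is given by multipliers which are bounded and convergent in $\cC^\infty_c(\RR^2)$. This implies the claims about it.
\end{proof}

\end{document}
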